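\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbf{R})}
\newcommand{\M}{\mathcal{M}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}

\title[The spectral gap of strata]{Bounds on the spectral gap of strata of Abelian and quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectral gap of the $\SL$ action is at least an inverse polynomial in the dimension on every genus zero stratum of quadratic differentials and on every hyperelliptic component of a stratum of Abelian differentials. On an arbitrary stratum component of dimension $d$ we obtain the bound $d^{-Cd}$. This gives quantitative mixing rates for the Teichmüller geodesic and horocycle flows. The proof reduces the spectral gap, with polynomial loss, to Poincaré inequalities for Rauzy--Veech induction.
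\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{AH21}, Arana-Herrera proved that proper Teichmüller horocycle flow orbit closures have Hausdorff codimension at least half the polynomial mixing rate of the flow. That rate is determined by the spectral gap of the $\SL$ action. He asked for a quantitative estimate of this gap on strata of Abelian or quadratic differentials.

The gap is positive by work of Avila, Gouëzel, and Yoccoz \cite{AGY06}, Avila and Resende \cite{AR12}, and Avila and Gouëzel \cite{AG13}. Magee \cite{Mag19} showed that it is uniform along congruence covers of a fixed stratum of Abelian differentials. These results do not say how the gap depends on the stratum, and we know of no earlier lower bound in terms of the dimension. In this paper we prove such bounds.

Let $\M$ be a connected component of a stratum of unit area Abelian or quadratic differentials, with labelled singularities, and let $\mu$ be its Masur--Veech probability measure. The Laplacians of the Teichmüller discs, taken with curvature $-1$, define a non-negative operator on the $\mathrm{SO}(2)$-invariant functions of zero average in $L^2(\mu)$. Denote by $\gap(\M)$ the smaller of $1/4$ and the bottom of its spectrum. Forgetting the labels can only increase this number.

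\begin{theorem}\label{theo:zero}
There exists an absolute constant $C>0$ such that every genus zero stratum $\M$ of quadratic differentials of complex dimension $d$ satisfies
\[
\gap(\M)\geq d^{-C}.
\]
The same bound holds for the hyperelliptic components $\mathcal{H}^{\mathrm{hyp}}(2g-2)$ and $\mathcal{H}^{\mathrm{hyp}}(g-1,g-1)$, for which $d=2g$ and $d=2g+1$.
\end{theorem}

There is no restriction on the orders of the zeroes. In particular, the theorem applies to the Teichmüller geodesic flow over the moduli space of spheres with $n$ marked points. For all other strata we obtain a weaker bound.

\begin{theorem}\label{theo:all}
There exists an absolute constant $C>0$ such that every component $\M$ of complex dimension $d$ of a stratum of Abelian or quadratic differentials satisfies
\[
\gap(\M)\geq d^{-Cd}.
\]
\end{theorem}

The constants are effective, but we do not compute them. Both theorems translate into statements about the horocycle flow $\{u_t\}_{t\in\R}$.

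\begin{corollary}\label{cor:horo}
Let $\gamma=d^{-C}$ in the setting of Theorem \ref{theo:zero} and $\gamma=d^{-Cd}$ in the setting of Theorem \ref{theo:all}. Correlations of smooth, compactly supported functions on $\M$ are $O(e^{-\gamma t})$ for the geodesic flow and $O(t^{-\gamma})$ for the horocycle flow. Every proper horocycle flow orbit closure in $\M$ has Hausdorff codimension at least $\gamma/2$.
\end{corollary}

The proof has three ingredients. First, a small eigenvalue produces a \emph{real} pole in the Laplace transform of a correlation function. We therefore only need transfer operators with parameter near zero, and the oscillatory estimates of \cite{AGY06} play no role. Second, in every stratum, Rauzy--Veech induction contracts its height parameters in a time polynomial in $d$. We prove this through a quantitative version of an argument of Boshernitzan \cite{Bos85}. Together, these facts reduce the problem to Poincaré inequalities on the cones of zippered rectangles and on the Rauzy diagram. Third, in genus zero, the measure on each cone is a product of log-concave measures, and the Rauzy diagram is a rapidly mixing graph of plane trees. We follow Kerckhoff \cite{Ker85} and \cite{AGY06} in treating the induction as a random process, and Pollicott \cite{Pol85} in expressing Laplace transforms through transfer operators.

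\subsection*{Open questions.} Only the last ingredient uses genus zero. We have not been able to replace it in general.

\begin{question}
Is $\gap(\M)\geq d^{-C}$ for every stratum component? By Theorem \ref{theo:criterion}, polynomial bounds in (\ref{eq:P1}) and (\ref{eq:P2}) would suffice.
\end{question}

\begin{question}
Is the gap of the principal stratum of Abelian differentials bounded below independently of the genus?
\end{question}

\subsection*{Outline of the paper.} The contraction estimate is proved in \S2. In \S3 we use it to bound the spectral gap in terms of two Poincaré constants. In \S4 we estimate these constants and deduce the results above. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line, and $g_t:=\mathrm{diag}(e^t,e^{-t})$.

\section{Rauzy--Veech induction}

\subsection*{Outline of this section.} We recall the induction and interpret it as a Markov chain. We then show that it contracts in polynomial time from every initial state. See Proposition \ref{prop:contraction}.

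\subsection*{Zippered rectangles.} Let $\widehat\M$ be a component of the finite cover of $\M$ obtained by choosing a horizontal separatrix. In genus zero we choose the separatrix at a fixed simple pole, which we call \emph{inactive}. All other singularities are \emph{active}. In positive genus every singularity is active.

Consider a surface without horizontal or vertical saddle connections. An initial segment $I$ of the chosen separatrix is \emph{admissible} if its right endpoint is joined to an active singularity by a vertical segment, the \emph{stem}, that misses the interior of $I$. A \emph{prong} is the part of a vertical separatrix between an active singularity and its first intersection with the interior of $I$. The stem is part of a prong.

Cutting along $I$ and the prongs produces rectangles. Their number is the complex dimension of $\M$, or one more for quadratic differentials of positive genus. The difference does not affect our bounds, so from now on $d\geq2$ is the number of rectangles. Denote their widths by $\lambda=(\lambda_\alpha)$ and their heights by $q=(q_\alpha)$, and let $|q|:=\sum_\alpha q_\alpha$. The area is $A=\langle\lambda,q\rangle$. Denote by $\ell=(\ell_j)$ the lengths of the prongs and of the stem; there are at most $2d$ of them. The combinatorics of the decomposition, including the side of $I$ on which the stem lies, is its \emph{type}. We use the following standard facts \cite{Mas82,Vee82,BL09}.

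\begin{enumerate}
\item[(R1)] There are at most $d^{Cd}$ types. For a type $e$ the pair $(\lambda,\ell)$ ranges over a product of cones $\Lambda_e\times T_e$. The cone $\Lambda_e$ is $\R_+^d$, except for quadratic differentials of positive genus, where one also requires the two sides of $I$ to have equal length. The cone $T_e$ consists of the positive $\ell$ for which the two vertical sides of each rectangle have equal length. Each $\ell_j$ occurs exactly twice in these equations, with signs $\pm1$. Each height is a sum of one or two of the $\ell_j$, and $\ell_j\leq\max_\alpha q_\alpha$.

\item[(R2)] Two distinct rectangles $a$ and $b$ lie above and below the right end of $I$. The one on the side opposite to the stem is the \emph{holder}. The induction $\mathcal{R}$ passes to the next shorter admissible segment. The wider of $a$ and $b$ \emph{wins} and becomes the holder. If $a$ wins, then $\lambda_a$ is replaced by $\lambda_a-\lambda_b$ and $q_b$ by $q_a+q_b$. The old type $e$ and the winner determine the new type $e'$ and unimodular changes of $\lambda$ and $\ell$. We call this an \emph{arrow} $e\to e'$. The graph of types and arrows is connected.

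\item[(R3)] Up to null sets, $\mathcal{R}$ is a bijection preserving Lebesgue measure. It commutes with $g_t(\lambda,\ell)=(e^t\lambda,e^{-t}\ell)$. The space $\Omega$ of triples $(e,\lambda,\ell)$ of unit area maps to $\widehat\M$ by a local diffeomorphism. Up to null sets, this map identifies $\Omega/\mathcal{R}$ with $\widehat\M$ and Lebesgue measure with the finite Masur--Veech measure.
\end{enumerate}

Our genus zero convention is obtained from the usual one by erasing the vertical separatrix of the pole and skipping the segments whose stem ends at the pole. The two sides of $I$ then form a single interval with the pole as its midpoint. This is why the widths are unconstrained.

We will also use that a positive solution of the switch equations of a train track is a positive combination of solutions with entries in $\{0,1,2\}$. To see this, lift it to the orientation cover and decompose the lift into simple cycles. By (R1), this applies in particular to $T_e$.

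\subsection*{The Markov chain.} A \emph{state} is a pair $x=(e,\ell)$ with $\ell\in T_e$. Let
\[
V(x):=\int_{\Lambda_e}e^{-\langle\lambda,q\rangle}\,d\lambda,
\]
and let $\P_x$ be the probability measure $V(x)^{-1}e^{-\langle\lambda,q\rangle}d\lambda$ on $\Lambda_e$. Notice that $\E_xA\leq d$. Under $\P_x$ there are almost surely no vertical saddle connections, and the induction produces states $x=x_0,x_1,\dots$ with heights $q^{(n)}$. By (R2), a path of $n$ arrows has probability $V(x_n)/V(x)$, and given this path the new widths have law $\P_{x_n}$. Thus $(x_n)$ is a Markov chain. By (R3) it preserves the measure $m:=V\,d\ell$.

The chain commutes with scaling $\ell$, so it descends to $X:=\bigsqcup_eX_e$, where $X_e:=T_e/\R_+$. We write $m=\overline m\otimes d\log|q|$. The quantity $|q^{(n)}|$ increases to infinity and at most doubles at each step. Let $n(t)$ be the first $n$ with $|q^{(n)}|\geq e^t|q^{(0)}|$.

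For a tangent vector $\dot\ell$ to $X_e$ at $\ell$ define
\[
\|\dot\ell\|:=\osc(\dot\ell/\ell):=\max_j\dot\ell_j/\ell_j-\min_j\dot\ell_j/\ell_j.
\]
We denote by $|\nabla F|$ the dual norm of the differential of a function $F$. If $L$ and $L'$ are non-zero combinations of the $\ell_j$ with non-negative coefficients, then
\begin{equation}\label{eq:ratio}
|\nabla\log(L/L')|\leq1.
\end{equation}
A path of arrows acts linearly on $\ell$, and acts on $q$ by a non-negative matrix $B$. Its \emph{contraction} at $x$ is the least $J\geq0$ such that its derivative at $x$ has norm at most $J$ and
\[
\osc(Bp/Bq)\leq J\cdot\osc(p/q)\quad\text{for all }p\in\R^d,
\]
where quotients are taken coordinatewise. After at least one step, each length is an old prong length plus a sum of old heights. Hence $J\leq1$. Contractions are submultiplicative along paths.

\subsection*{Boshernitzan's argument.} Fix a state $x$ with $|q|=1$. For $T\geq1$ let $\Gamma(T)$ be a union of initial segments, of lengths in $(T,2T)$, of all the vertical separatrices, including that of the inactive pole. Vertical holonomies between singularities lie in a countable set determined by $\ell$. We can thus choose the lengths, independently of $\lambda$, so that no horizontal segment joins a tip of $\Gamma(T)$ to another tip or to a singularity.

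A \emph{tie} is a maximal horizontal segment disjoint from $\Gamma(T)$. Draw a horizontal segment through each tip, in both directions, until it meets $\Gamma(T)$. These segments cut the complement of $\Gamma(T)$ into at most $3d$ rectangles, which we call \emph{branches}. Collapsing the ties gives a connected train track. The heights of the branches add up to the length of $\Gamma(T)$, which is at most $4dT$.

\begin{lemma}\label{lem:width}
For every $s>0$, the $\P_x$-probability that some branch has width at most $s$ is at most $24d^2Ts$.
\end{lemma}

\begin{proof}
Condition on the gluing pattern of the branches, their heights, and the positions of $I$ and of the singularities. There are countably many possibilities. Any positive widths satisfying the switch equations can be glued according to the same pattern. The resulting surface contains $I$ and the prongs in the same positions, so it has state $x$, and its vector $\lambda$ is a linear function of the widths.

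Fix a branch, and choose a solution of the switch equations with entries in $\{0,1,2\}$ that is positive on this branch. Adding $s$ times this solution to the widths translates $\lambda$ and preserves the pattern. It makes the branch wider than $s$ and increases the area by at most $8dTs$. So the branch is wider than $s$ with conditional probability at least $e^{-8dTs}$. Now sum over the branches.
\end{proof}

\begin{proposition}\label{prop:average}
Let $T_0\geq1$ and $\zeta\in(0,1)$. With $\P_x$-probability at least $1-\zeta$ the following holds. For every measurable $[0,1]$-valued function $f$ that is constant on the ties of $\Gamma(T_0)$, the average of $f$ on any segment of a non-singular vertical leaf of length at least $T_0\exp(Cd^4/\zeta^4)$ is within $\zeta$ of its average on the surface.
\end{proposition}

\begin{proof}
Consider the scales $T=2^jT_0$ with $1\leq j\leq K$, and let $\beta:=\zeta/(288d^2)$. Call $T$ \emph{good} if all branches of $\Gamma(3T)$ are wider than $\beta/T$. By Lemma \ref{lem:width} and Markov's inequality, with probability at least $1-\zeta$, half of the scales are good and $A\leq2d/\zeta$. Assume this is the case.

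Let $h_T$ be the average of $f$ along vertical leaves against the kernel $T^{-1}(1-|t|/T)_+$. Since the kernel is even, no orientation is needed. A tie of $\Gamma(3T)$ can be moved vertically a distance $T$ in either direction without meeting $\Gamma(T_0)$. Hence $h_T$ is constant on these ties and defines a continuous function on the train track. Let $h_T'$ be its vertical derivative. If $T$ is good, integrating $|h_T'|$ over the track and applying the Cauchy--Schwarz inequality gives
\[
\osc(h_T)^2\leq12dT\cdot(T/\beta)\cdot\|h_T'\|^2_{L^2}.
\]
On the orientation cover, $f\mapsto Th_T'$ is a spectral multiplier of the vertical flow of size at most $C\min\{|T\xi|,|T\xi|^{-1}\}$ at frequency $\xi$. Summing over dyadic scales yields $\sum_TT^2\|h_T'\|_{L^2}^2\leq CA$. Therefore some good scale satisfies $\osc(h_T)^2\leq Cd^4/(\zeta^2K)$.

For $K=\lceil Cd^4/\zeta^4\rceil$ we get $\osc(h_T)\leq\zeta/2$. The functions $f$ and $h_T$ have the same average on the surface, and their averages on a vertical segment of length $L$ differ by at most $2T/L$. The result follows.
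\end{proof}

\subsection*{Contraction.} The next proposition is the main result of this section.

\begin{proposition}\label{prop:contraction}
There exists $t_0\in[1,d^C]$ such that, for every state $x$ with $|q|=1$, the following holds with $\P_x$-probability at least $99/100$. All lengths $\ell_j$ at time $n(t_0)$ are at least $1$, and the path up to that time has contraction at most $1/100$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:average} with $T_0=1$ and $\zeta=1/400$. Choose $T_1=\exp(Cd^4)\geq400$ so that its conclusion applies to segments of length at least $T_1-1$. Let $E\subseteq I$ be the tie of $\Gamma(T_1)$ adjacent to the left endpoint of $I$. Outside two more events of probability at most $1/400$ each, $|E|\geq c/(d^2T_1)$ and $A\leq400d$.

Let $f$ be the indicator function of the region swept out by moving $E$ upwards a distance $T_1$. It is constant on the ties of $\Gamma(3T_1)$. The left half of $E$ does not meet itself during this motion: otherwise the separatrix traced by its left endpoint would enter $E$ or be a saddle connection. Thus the region has area at least $|E|T_1/4$, and the average of $f$ is at least $c/d^3$. Apply Proposition \ref{prop:average} again, with $T_0=3T_1$ and $\zeta=\min\{c/(2d^3),1/400\}$. Outside a fourth event of probability at most $1/400$, every non-singular vertical segment of length $T_2:=\exp(Cd^{16})$ meets $E$.

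Let $t_0:=\log(2dT_2)$. While the admissible segment contains $E$, all heights are at most $T_2$. So at time $n(t_0)$ its right endpoint lies inside $E$. As $E$ misses $\Gamma(T_1)$, all lengths and all heights are then at least $T_1$.

Let $p\in\R^d$ satisfy $0\leq p/q\leq1$, and let $f_p$ equal $p_\alpha/q_\alpha$ on the original rectangle $\alpha$. This function is constant on the ties of $\Gamma(1)$. Each coordinate of $Bp/Bq$ is the average of $f_p$ on a vertical segment crossing a new rectangle. It is therefore within $1/400$ of the average of $f_p$ on the surface.

Similarly, let $\dot\ell$ be a tangent vector with $0\leq\dot\ell/\ell\leq1$, and take $p=\dot q$. Each new prong, and the new stem, consists of an old prong, of length at most $1$, followed by full crossings of old rectangles. The same sequence of crossings occurs on a nearby non-singular leaf. So the logarithmic derivative of each new length is within $1/400+1/T_1$ of the average of $f_p$. Both oscillations are at most $1/100$.
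\end{proof}

\section{A criterion for spectral gap}

\subsection*{Outline of this section.} We observe the Markov chain at sparse random times and study the transfer operators of the resulting process. This gives a lower bound on the spectral gap in terms of two Poincaré constants. See Theorem \ref{theo:criterion}.

\subsection*{Sampling.} Fix a large absolute constant $C_0$ and set
\[
t_1:=t_0+2+\log(2d),\qquad\epsilon:=\lceil C_0d^5t_1\rceil^{-1},\qquad\eta:=\epsilon/(C_0d^2).
\]
A \emph{cutoff} is a function $\omega$ on $X$ with the following two properties. On each $X_e$ it is a product of at most $2d$ factors $(L/L')^\epsilon$, where $L\leq L'\leq2d|q|$ are non-zero combinations of the $\ell_j$ with non-negative integer coefficients. Moreover, it satisfies the second of the inequalities
\begin{equation}\label{eq:cutoff}
\left(\frac{\min_j\ell_j}{2d|q|}\right)^{2d\epsilon}\leq\omega\leq2\left(\frac{\min_\alpha q_\alpha}{|q|}\right)^{\epsilon}.
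\end{equation}
The first inequality is automatic. Fix a cutoff and define
\[
\kappa:=\frac{q_{\mathrm{holder}}}{q_a+q_b},\qquad w:=\eta\,\kappa\,\omega.
\]
By (\ref{eq:ratio}), $|\nabla\log w|\leq2$. Given the chain, \emph{sample} each time $n\geq1$ independently with probability $w(x_n)$. Let $N$ be the first sampled time.

\begin{lemma}\label{lem:sampling}
Along every path, $\sum_{n=0}^{n(t_1)}w(x_n)\leq1/100$. Moreover, for every state $x$, $\P_x(N\leq n(t_1))\geq\eta/4$.
\end{lemma}

\begin{proof}
Assume $|q^{(0)}|=1$. For $n\leq n(t_1)+1$ the quantity $\Theta_n:=\sum_\alpha\log(4e^{t_1}/q_\alpha^{(n)})$ is non-negative and decreasing, and $\omega(x_n)\leq Ce^{-\epsilon\Theta_n/d}$ by (\ref{eq:cutoff}).

If the holder wins at time $n$, then $\Theta$ drops by at least $\kappa(x_n)$. In any $d$ successive changes of holder some holder is repeated. Since heights never decrease, at one of these changes the winner is at least as tall as the loser, and $\Theta$ drops by at least $\log2$. Hence, for each integer $k\geq0$, the sum of $\kappa(x_n)$ over the times with $\Theta_n\in[k,k+1)$ is at most $Cd$. It follows that $\sum_nw(x_n)\leq C\eta d^2/\epsilon\leq1/100$.

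On the event of Proposition \ref{prop:contraction}, (\ref{eq:cutoff}) gives $\omega(x_n)\geq1/2$ for $n(t_0)\leq n\leq n(t_1)$. Between these two times $\log\max_\alpha q_\alpha$ grows by at least $2$. In one step it grows by at most $\min\{q_a,q_b\}/\max\{q_a,q_b\}\leq2\kappa$. So the sum of $w(x_n)$ over these times is at least $\eta/2$, which proves the second claim.
\end{proof}

Let $r:=\log(|q^{(N)}|/|q^{(0)}|)$, and let $J$ be the contraction of the path up to time $N$. Lemma \ref{lem:sampling} and the Markov property give $\P_x(N>n(t_0))\geq99/100$ and $\P_x(r>k(t_1+1))\leq(1-\eta/4)^k$. Together with Proposition \ref{prop:contraction}, this shows that for some $\sigma\in[d^{-C},1]$ and all $x$,
\begin{equation}\label{eq:moments}
\P_x(r\geq1)\geq1/2,\qquad\E_xe^{\sigma r}\leq2,\qquad\E_xJ^4\leq1/16.
\end{equation}

By Lemma \ref{lem:sampling}, the sum of $w$ over the points of an $\mathcal{R}$-orbit with $0\leq\log|q|\leq1$ is at most $1$. By (R3), the measure $w\overline m$ is therefore finite. Let $\nu$ be its normalization to a probability measure on $X$. Let $X_0:=x_0$, and let $X_1,X_2,\dots\in X$ be the states at the sampled times. The invariance of $\overline m$ implies that $\nu$ is sub-invariant for this induced chain. As $\nu$ is finite and $N<\infty$ almost surely, $\nu$ is stationary. We write $\E$ for the expectation when $X_0$ has law $\nu$, and $\|\cdot\|_p$ for the corresponding $L^p$ norms.

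\subsection*{Statement of main result.} For a function $F$ on $X$ let $F_e$ be its $\nu$-average on $X_e$. For an arrow $e\to e'$ taking $x$ to $x'$, define its \emph{flux} by
\[
\Phi(e\to e'):=\int_{X_e}\P_x(e\to e')\,w(x')\,d\nu(x).
\]
This is the stationary probability that the chain follows this arrow and $N=1$.

\begin{theorem}\label{theo:criterion}
Let $P_1,P_2\geq1$. Suppose that, for some cutoff, for every type $e$, and for every $F\in L^2(\nu)$ with $|\nabla F|\in L^2(\nu)$,
\begin{gather}
\int_{X_e}|F-F_e|^2\,d\nu\leq P_1\int_{X_e}|\nabla F|^2\,d\nu,\label{eq:P1}\\
\sum_e\nu(X_e)\,|F_e-\nu(F)|^2\leq P_2\sum_{e\to e'}\Phi(e\to e')\,|F_e-F_{e'}|^2.\label{eq:P2}
\end{gather}
Then $\gap(\M)\geq d^{-C}/(P_1P_2)$.
\end{theorem}

Assume these hypotheses for the rest of the section. Let $\mathcal{E}(F):=\E|F(X_1)-F(X_0)|^2$. By the triangle inequality and (\ref{eq:P1}), the sum on the right of (\ref{eq:P2}) is at most $3\mathcal{E}(F)+6P_1\|\nabla F\|_2^2$. Thus, with $P:=7P_1P_2$,
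\begin{equation}\label{eq:P}
\Var_\nu(F)\leq P\left(\|\nabla F\|_2^2+\mathcal{E}(F)\right).
\end{equation}

\subsection*{Transfer operators.} Let $\mathcal{B}$ be the Sobolev space on $X$ with norm $\|F\|_2+\|\nabla F\|_2$, and let $\mathcal{B}_0$ be the subspace of functions of zero average. For $s\in\mathbf{C}$ define
\[
\mathcal{L}_sF(x):=\E_x\left[e^{-sr}F(X_1)\right].
\]

\begin{proposition}\label{prop:resolvent}
There exists $\delta_0\in[d^{-C}/P,\,\sigma/8]$ such that $(1-\mathcal{L}_s)^{-1}$ exists on $\mathcal{B}$ and is holomorphic for $0<|s|<\delta_0$.
\end{proposition}

\begin{proof}
The function $\mathcal{L}_sF$ is a sum over paths. The probability of following a given path of length $n$ and having $N=n$ is
\[
\frac{V(x_n)}{V(x)}\cdot w(x_n)\prod_{0<k<n}(1-w(x_k)).
\]
Let $Z$ be its logarithmic derivative along a vector of norm at most $1$, represented so that $0\leq\dot\ell/\ell\leq1$. The logarithmic derivatives of $V(x)$ and $V(x_n)$ are of the form $-\E\langle\lambda,\dot q\rangle$ with $0\leq\dot q\leq q$, so they lie in $[-d,0]$. Hence $|Z|\leq d+2+4W$, where $W:=\sum_{0<k<N}w(x_k)$. The definition of sampling gives $\P_x(W\geq y)\leq e^{-y}$, so $\E_xZ^4\leq Cd^4$. The derivative $\dot r$ of $r$ satisfies $|\dot r|\leq1$ by (\ref{eq:ratio}). The derivative of $\mathcal{L}_sF$ is
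\begin{equation}\label{eq:derivative}
\E_x\left[e^{-sr}\left(dF(\dot X_1)+(Z-s\dot r)F(X_1)\right)\right],\qquad\|\dot X_1\|\leq J.
\end{equation}
We apply the Cauchy--Schwarz inequality, (\ref{eq:moments}), and stationarity. For $|s|\leq\sigma/8$, they show that the sum over paths converges in $\mathcal{B}$, that $\mathcal{L}_s$ is holomorphic, and that
\begin{equation}\label{eq:perturbation}
\|\mathcal{L}_s-\mathcal{L}_0\|_{\mathcal{B}}\leq d^C|s|.
\end{equation}
Taking $s=0$ and $F=1$ in (\ref{eq:derivative}) gives $\E_xZ=0$. For $s=0$ we may therefore replace $F(X_1)$ by $F(X_1)-F(x)$. Since $\E_xJ^2\leq1/4$, we obtain
\begin{equation}\label{eq:gradient}
\|\nabla\mathcal{L}_0F\|_2\leq\tfrac12\|\nabla F\|_2+Cd\,\mathcal{E}(F)^{1/2}.
\end{equation}

Let $F\in\mathcal{B}_0$, $z\in[0,1]$, and $G:=(1-z\mathcal{L}_0)F$. We have
\[
\Re\langle G,F\rangle=(1-z)\|F\|_2^2+\tfrac z2\,\mathcal{E}(F)\geq\tfrac14\,\mathcal{E}(F).
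\]
By (\ref{eq:gradient}), $\|\nabla F\|_2\leq2\|\nabla G\|_2+Cd\,\mathcal{E}(F)^{1/2}$. Substituting into (\ref{eq:P}) gives
\[
\|F\|_2^2\leq CP\left(\|\nabla G\|_2^2+d^2\|G\|_2\|F\|_2\right).
\]
It follows that $\|F\|_\mathcal{B}\leq CPd^2\|G\|_\mathcal{B}$, uniformly in $z$. By the method of continuity, $1-\mathcal{L}_0$ is invertible on $\mathcal{B}_0$, with inverse of norm at most $CPd^2$.

Write $1-\mathcal{L}_s$ in blocks with respect to $\mathcal{B}=\mathbf{C}\oplus\mathcal{B}_0$. By (\ref{eq:perturbation}), for $|s|\leq d^{-C}/P$, the block on $\mathcal{B}_0$ has an inverse of norm at most $CPd^2$. The off-diagonal blocks have norm at most $d^C|s|$. The Schur complement is the scalar
\[
\E(1-e^{-sr})+O(d^CP|s|^2)=s\,\E r+O(d^CP|s|^2).
\]
As $\E r\geq1/2$, it does not vanish for $0<|s|<d^{-C}/P$.
\end{proof}

\subsection*{Correlations.} For real functions $\psi_1,\psi_2\in L^2(\mu)$ and $\Re s>0$ let
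\[
\rho(s):=\int_0^\infty e^{-st}\langle\psi_1\circ g_t,\psi_2\rangle\,dt.
\]

\begin{proposition}\label{prop:laplace}
There exists an open set $\mathcal{U}\subseteq\M$ of full measure such that, for all $\psi_1,\psi_2\in C_c^\infty(\mathcal{U})$, the function $\rho$ extends holomorphically to $0<|s|<\delta_0$.
\end{proposition}

\begin{proof}
Implied constants in this proof may depend on $\M$, $\psi_1$, and $\psi_2$. Almost every point of $\M$ has an evenly covered neighborhood whose lifts to $\widehat\M$ are diffeomorphic images of open subsets of $\Omega$. Let $\mathcal{U}$ be the union of these neighborhoods. By (R3) and a partition of unity, the lift of $\psi_i$ to $\Omega$ equals $\sum_{n\in\Z}\widehat\psi_i\circ\mathcal{R}^n$ almost everywhere, for some $\widehat\psi_i\in C_c^\infty(\Omega)$. Up to a constant factor, the correlation is
\[
\sum_{n\in\Z}\int_\Omega\widehat\psi_1(g_t\mathcal{R}^n\xi)\,\widehat\psi_2(\xi)\,d\xi.
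\]
The terms with $n\leq0$ all vanish for large $t$, and those with $n>0$ all vanish for large $-t$. Changing $\rho$ by an entire function, we may thus sum over $n>0$ and integrate over all $t\in\R$.

On the section $\{|q|=1\}\subseteq\Omega$ define the smooth, compactly supported functions
\[
\Psi_1:=\frac1w\int_\R e^{-su}\,\widehat\psi_1\circ g_u\,du,\qquad\Psi_2:=\frac1w\int_\R e^{su}\,\widehat\psi_2\circ g_u\,du.
\]
They are entire in $s$. Let $\xi_k$ be the point of this section with state $X_k$ and with widths proportional to those at the $k$-th sampled time. Let $r_k$ be the total increase of $\log|q|$ up to that time. Write $\xi=g_u\xi_0$ and change variables in $t$. Up to a constant factor and an entire summand, $\rho(s)$ becomes
\begin{equation}\label{eq:sum}
\sum_{k\geq0}\E\left[\Psi_2(\xi_0)\,e^{-sr_k}\,\Psi_1(\xi_k)\right].
\end{equation}

Let $\mathcal{F}_l$ be generated by $X_0$ and by the path and the sampling up to the $l$-th sampled time. Let $B$ be the matrix of this path. The areas $a_\beta$ and $a'_\alpha$ of the rectangles of $\xi_0$ and $\xi_l$ satisfy
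\[
a_\beta=\sum_\alpha a'_\alpha\,\frac{B_{\alpha\beta}q_\beta}{(Bq)_\alpha},\qquad\sum_\alpha a'_\alpha=1.
\]
So $\mathcal{F}_l$ determines each $a_\beta$ up to an error bounded by the contraction of the path. By (\ref{eq:moments}), this error has $L^4$ norm at most $2^{-l}$. Write $\Psi_2(\xi_0)=\sum_{l\geq0}D_l$, where $D_0+\dots+D_l=\E[\Psi_2(\xi_0)\mid\mathcal{F}_l]$. Then $\|D_l\|_4=O(2^{-l})$. For $|s|<\delta_0$, (\ref{eq:moments}) also gives $\|e^{|s|r_l}\|_4\leq2^{l/4}$.

Let $G(x):=\E_x\Psi_1(\xi_0)$, which belongs to $\mathcal{B}$. For $\Re s>0$ the operator $\mathcal{L}_s$ has norm less than $1$ on $L^2(\nu)$, by (\ref{eq:moments}). By the Markov property, (\ref{eq:sum}) equals
\[
\sum_{l\geq0}\left(\sum_{k<l}\E\left[D_l\,e^{-sr_k}\Psi_1(\xi_k)\right]+\E\left[D_l\,e^{-sr_l}\left((1-\mathcal{L}_s)^{-1}G\right)(X_l)\right]\right).
\]
By Hölder's inequality and Proposition \ref{prop:resolvent}, this series converges locally uniformly on $0<|s|<\delta_0$.
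\end{proof}

\subsection*{Proof of the main result.} It remains to check that a small eigenvalue is detected by functions supported in $\mathcal{U}$. We use three known results.
\begin{itemize}
\item The spectrum defining $\gap(\M)$ meets each interval $[0,1/4-\zeta]$, $\zeta>0$, in finitely many positive eigenvalues of finite multiplicity \cite{AG13}.
\item Let $\delta\in(0,1]$. In a unitary representation whose Laplacian has no spectrum below $\delta(2-\delta)/4$, matrix coefficients of smooth vectors are $O(\|g\|^{-\gamma})$ for every $\gamma<\delta$ \cite{Rat87}.
\item A closed subset of $\M$ that is invariant under the connected upper triangular group, or under the lower triangular one, is $\SL$-invariant \cite[Theorem 2.1]{EMM15}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
Write $\gap(\M)=\delta(2-\delta)/4$ with $\delta\in(0,1]$. It suffices to show that $\delta\geq\delta_0$. Suppose not. Then $L^2(\mu)$ contains a finite, non-zero number of copies of the complementary series with this eigenvalue.

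In the usual model of this representation, smooth vectors are functions on $\R$ of size $O(|y|^{\delta-2})$ at infinity. The inner product has kernel $|y-y'|^{-\delta}$, and $g_t$ acts by $f(y)\mapsto e^{(2-\delta)t}f(e^{2t}y)$. Thus, in each copy,
\[
\lim_{t\to\infty}e^{\delta t}\langle f_1\circ g_t,f_2\rangle=\int_\R f_1(y)\,dy\cdot\int_\R\overline{f_2(y)}\,|y|^{-\delta}\,dy.
\]
On the orthogonal complement of these copies and of the constants, the limit is zero by the first two results above. So
\[
b(f_1,f_2):=\lim_{t\to\infty}e^{\delta t}\left(\langle f_1\circ g_t,f_2\rangle-\mu(f_1)\overline{\mu(f_2)}\right)
\]
is a non-zero continuous form on the smooth vectors of $L^2(\mu)$. By the formula above, in each variable it transforms by a character of one of the two triangular groups.

Let $\psi_1,\psi_2\in C_c^\infty(\mathcal{U})$ be real. The function $\rho$ continues to $\Re s>-\delta$ with at most a pole at $0$, and $(s+\delta)\rho(s)\to b(\psi_1,\psi_2)$ as $s\downarrow-\delta$. By Proposition \ref{prop:laplace}, $b(\psi_1,\psi_2)=0$.

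Fix $\psi_2$. The support $Y$ of the distribution $b(\cdot,\psi_2)$ misses $\mathcal{U}$, so it has measure zero. It is invariant under a triangular group, hence under $\SL$. The space $C_c^\infty(\M\setminus Y)$ is then dense in $L^2(\mu)$ and stable under convolution with $C_c^\infty(\SL)$. It is therefore dense in the space of smooth vectors, and $b(\cdot,\psi_2)=0$. The same argument in the second variable gives $b=0$, a contradiction.
\end{proof}

\section{Poincaré inequalities}

\subsection*{Outline of this section.} We verify the hypotheses of Theorem \ref{theo:criterion}, first crudely for all strata and then with polynomial constants in genus zero. We use the following inequality \cite{KLS95,Bob99}: a probability measure $\pi$ on $\R^k$ with log-concave density satisfies
\begin{equation}\label{eq:KLS}
\Var_\pi(F)\leq C\int|y|^2\,d\pi(y)\cdot\int|dF|^2\,d\pi,
\end{equation}
where both norms are Euclidean.

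\subsection*{Arbitrary strata.} Here it is enough to know the measure $\nu$ up to factors $d^{Cd}$.

\begin{proof}[Proof of Theorem \ref{theo:all}]
Take the cutoff $\omega:=\prod_j(\ell_j/|q|)^\epsilon$. Call two positive quantities \emph{comparable} if their ratio lies in $[d^{-Cd},d^{Cd}]$.

The cones $\Lambda_e$ and $T_e$ are spanned by vectors with entries in $\{0,1,2\}$. Triangulate them using these vectors. The corresponding simplices have disjoint interiors and lie in a cube of side $2$. Hence their number and their lattice determinants are at most $d^{Cd}$. Integrating over the simplicial cones of $\Lambda_e$ expresses $V$ as a sum of at most $d^{Cd}$ terms, each of them a determinant divided by a product of positive linear forms in $q$.

Subdivide each simplicial cone of $T_e$ according to the order of its coordinates. On the cell $c_1\geq\dots\geq c_D$, use the projective coordinates $y_j:=\log(c_j/c_{j+1})\geq0$. Every linear form occurring in $V$ or $w$ has non-negative integer coefficients at most $d^C$ in the $c_j$, so it is within a factor $d^C$ of a single $c_j$. Therefore $w\overline m$ is comparable to a sum of at most $d^{Cd}$ measures, each of the form
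\[
e^{-\langle a,y\rangle}\,dy\quad\text{on one cell},\qquad a_j\in\epsilon\Z,\quad|a_j|\leq Cd.
\]
Since $w\overline m$ is finite, every $a_j$ is at least $\epsilon$. Each of these measures thus has mass comparable to $1$, and so does its \emph{core} $\{\max_jy_j\leq1/d\}$. Moreover, $\|\dot\ell\|\leq\sum_j|\dot y_j|$, so by (\ref{eq:KLS}) each satisfies a Poincaré inequality with constant $d^C$.

For $\beta>0$ consider the convex set $K_e(\beta):=\{\ell\in T_e\colon|q|=1,\ \min_j\ell_j>\beta\}$. With $\beta=c/d^2$, it contains all the cores in $X_e$. On $K_e(\beta/2)$ the density of $\nu$ is comparable to a constant and $\|\dot\ell\|\leq d^C|\dot\ell|$. By (\ref{eq:KLS}), the restriction of $\nu$ to this set satisfies a Poincaré inequality with constant $d^{Cd}$. Comparing the average of $F$ on each cell with its average on $K_e(\beta/2)$, through the core, gives (\ref{eq:P1}) with $P_1=d^{Cd}$.

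An arrow $e\to e'$ maps $K_e(\beta)$ projectively into $K_{e'}(\beta/2)$. On $K_e(\beta)$ both its probability $V(x')/V(x)$ and the weight $w(x')$ are comparable to $1$. So every flux is at least $d^{-Cd}$. The graph of types is connected and has at most $d^{Cd}$ vertices, hence (\ref{eq:P2}) holds with $P_2=d^{Cd}$. Theorem \ref{theo:criterion} finishes the proof.
\end{proof}

\subsection*{Plane trees.} From now on $\M$ has genus zero. Call the $p:=d+1$ active singularities \emph{vertices}. A vertex $v$ of order $k_v-2$ has $k_v$ prongs. We call the $k_v$ sectors between them its \emph{half-edges}, and we label these in cyclic order. Every type has the same number of such labellings, so it is enough to prove Poincaré inequalities for labelled types. We have $\sum_vk_v=2p-3$. In particular, there are at least three \emph{leaves}, that is, vertices with $k_v=1$.

Every vertical side of a rectangle passes through a vertex and occupies a half-edge, except for the side of the holder that ends at the right endpoint of $I$. Attach this exceptional side to the vertex of the stem, which we call the \emph{marked} vertex. The complement of $I$ is a disc, so the rectangles are the edges of a plane tree.

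Deleting the holder leaves a \emph{configuration}: a matching of all half-edges but one that forms a forest with two components. The unmatched half-edge is called \emph{free}. The component not containing it is called the \emph{host}. A type amounts to a configuration, a corner of the host in which the exceptional side is inserted, and a sign that records on which side of it the right endpoint of $I$ lies. Gluing rectangles shows that all such data occur.

By (R2), the effect of an arrow is to slide the end of the winner at the marked vertex along the loser, to the other end of the loser. There are two cases.
\begin{itemize}
\item If the holder wins, the configuration and the sign do not change, and the corner advances one step around the host. These arrows visit all corners of the host cyclically.
\item If the holder loses, the sign changes. The edge $\{h,h'\}$ of the host next to the holder is broken, where $h$ lies at the marked vertex. The free half-edge is matched with $h$, and $h'$ becomes free.
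\end{itemize}
We call the second operation on configurations the \emph{exchange at $h$}. For each sign, the exchange at any half-edge $h$ of the host is realized by an arrow. A second exchange at $h$ undoes it.

\begin{proposition}\label{prop:trees}
Let $(F_e)$ be a function on types with arithmetic mean $\overline F$. Then
\[
\sum_e|F_e-\overline F|^2\leq d^C\sum_{e\to e'}|F_e-F_{e'}|^2.
\]
\end{proposition}

\begin{proof}
The types with a given configuration and sign form a cycle of length at most $2d$. The three ways of matching two of $h$, $h'$, and the free half-edge form a triangle of exchanges, so the sign can be reversed with three exchanges. It is therefore enough to prove the analogous inequality for the graph of configurations and exchanges.

\emph{Step 1: connectivity.} We claim that this graph is connected for every sequence of degrees $k_v\geq1$ with sum $2p-3$. Any leaf can be made free with at most two exchanges: one to put it in the host and one to detach it. This settles the case $p=3$. For $p>3$ take two configurations. We may assume that a leaf is free in the second one. Its host then contains a leaf $z$ matched with a half-edge $h$ at a vertex of degree at least $2$. In the first configuration, make $z$ free and then exchange at $h$. The two configurations now share an edge. Contract it and apply induction.

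Now suppose two configurations have the same free leaf and differ in at most three edges. Contracting their common edges gives an instance of bounded size. Hence they are joined by a bounded number of exchanges.

\emph{Step 2: a code for trees.} Fix two leaves $z$ and $z_0$. Configurations in which $z$ is free are trees on the remaining vertices. We root them at $z_0$ and encode them following Foata and Fuchs \cite{FF70}. For each non-leaf $v$, record the label $j_v$ of the half-edge pointing to the root. Call the other half-edges of $v$ \emph{slots}, and number them $1,\dots,k_v-1$ after transposing the labels $j_v$ and $k_v$. The half-edge of $z_0$ is also a slot. Order the remaining leaves. List the slots on the path from the root to the first leaf, then the slots not yet listed on the path to the second leaf, and so on.

This is a bijection between trees and pairs consisting of a tuple $(j_v)$ and an ordering $s_0,s_1,\dots$ of the slots that starts at $z_0$. Indeed, the child at $s_i$ is the vertex of $s_{i+1}$ if that vertex has not appeared before. Otherwise, or if $s_i$ is the last slot, it is the next leaf. Changing one $j_v$, or transposing two consecutive slots other than $s_0$, changes at most three edges. These moves define a product of complete graphs with the adjacent transposition graph of a symmetric group of degree at most $d$. Such a product has Poincaré constant at most $d^C$.

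\emph{Step 3: comparison.} By Step 1, each move of Step 2 is realized by a bounded number of exchanges, and each configuration is within two exchanges of one in which $z$ is free. The exchange graph has degree at most $2d$, so each exchange is used by at most $d^C$ of these bounded paths. The Cauchy--Schwarz inequality along the paths finishes the proof.
\end{proof}

\subsection*{The measure in genus zero.} Fix a type. Let $h_1,\dots,h_k$ be the prong lengths at a vertex $v$, with indices taken cyclically. If $v$ is not marked, we call these the \emph{variables} of $v$. The sides of rectangles at $v$ then have lengths $h_i+h_{i+1}$. If $v$ is marked, write $h_1=S+H$, where $S$ is the length of the stem. The variables of $v$ are then $S,H,h_2,\dots,h_k$, and the sides have lengths
\[
H,\quad S+h_2,\quad h_2+h_3,\quad\dots,\quad h_k+h_1.
\]
The first of these is the height of the holder and the second is the height of its opponent. Thus $\kappa=H/(h_1+h_2)$.

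Let $\Sigma_v$ be the sum of the variables of $v$, and set
\[
\omega:=\prod_v\ \prod_{u\text{ a variable of }v}(u/\Sigma_v)^\epsilon.
\]
The ratio of two sides at $v$ is at least $\min u/(2\Sigma_v)$. Multiplying along a path in the tree shows that $\omega$ satisfies (\ref{eq:cutoff}). So $\omega$ is a cutoff.

We have $V=1/\prod_\alpha q_\alpha$. The cone $T_e$ is cut out by one equation $s_\alpha=s'_\alpha$ for each rectangle, where $s_\alpha$ and $s'_\alpha$ are the lengths of its sides. These equations define a map $\Z^{2d}\to\Z^d$. In its cokernel the variables identify all generators up to sign, and an unmarked leaf kills twice a generator. So the cokernel has order at most $2$. Up to this factor,
\[
m=\prod_udu\prod_\alpha\frac{\delta(s_\alpha-s'_\alpha)}{q_\alpha}=\prod_udu\prod_\alpha\frac{\delta(\log s_\alpha-\log s'_\alpha)}{s_\alpha s'_\alpha},
\]
where $\delta(\cdot)$ is the Dirac mass. Because the graph is a tree, the constraints only fix the relative scales of the vertices. Hence $\overline m$ is a product over the vertices of measures on their projectivized variables.

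At an unmarked vertex the factor is the projectivization $m_k$ of
\[
\frac{dh_1\cdots dh_k}{\prod_i(h_i+h_{i+1})}.
\]
At the marked vertex the factor, multiplied by $\kappa$, is the projectivization $m_k^*$ of
\begin{equation}\label{eq:marked}
\frac{dh_1\cdots dh_k}{\prod_i(h_i+h_{i+1})}\cdot\frac{dS}{S+h_2},\qquad0<S<h_1.
\end{equation}
Let $y$ be the vector of logarithms of the variables of a vertex, normalized so that its first coordinate is zero.

\begin{lemma}\label{lem:vertex}
The densities of $m_k$ and $m_k^*$ in the coordinates $y$ are log-concave. They are at most $e^{-\osc(y)}$ everywhere, and at least $C^{-k}$ on $\{|y|_\infty\leq1\}$.
\end{lemma}

\begin{proof}
Each density is a monomial in the variables divided by a product of positive linear forms. This gives log-concavity and the lower bound. The density of $m_k$ is
\[
\prod_i\frac{\sqrt{h_ih_{i+1}}}{h_i+h_{i+1}}\leq\exp\Big(-\frac12\sum_i\big|\log(h_i/h_{i+1})\big|\Big)\leq\frac{\min_ih_i}{\max_ih_i}.
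\]
The density of $m_k^*$ is the same expression multiplied by $(H/h_1)\cdot S/(S+h_2)$. So it is also at most $\min\{S,H\}/\max_ih_i$.
\end{proof}

\subsection*{Proofs of the main results.} We now combine the product formula with Proposition \ref{prop:trees}.

\begin{proof}[Proof of Theorem \ref{theo:zero}]
Let $\pi_e$ be the normalization of $\kappa\overline m$ on $X_e$. It is a product over the vertices. By Lemma \ref{lem:vertex}, at each vertex,
\begin{equation}\label{eq:tail}
\pi_e(|y|_\infty>R)\leq(Cd)^de^{-R/2}.
\end{equation}
Multiplication by $\omega$ preserves log-concavity, the product structure, and the bounds of Lemma \ref{lem:vertex}. So, on $X_e$, the normalization of $\nu$ is log-concave in the coordinates $y$ of all the vertices, with second moment at most $d^C$. Adjacent vertices share a side length, so $\|\dot\ell\|$ is at most the sum over the vertices of $\osc(\dot y)$. By (\ref{eq:KLS}), the inequality (\ref{eq:P1}) holds with $P_1=d^C$.

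By (\ref{eq:tail}), outside an \emph{exceptional set} of $\pi_e$-measure at most $c/d^2$, with $c$ as small as we like, every vertex has $|y|_\infty\leq Cd^2$. Outside this set $\log(|q|/\min_j\ell_j)\leq Cd^3$. By (\ref{eq:cutoff}) and the choice of $\epsilon$, we then have $\omega(x)\geq1/2$, and $\omega(x')\geq1/2$ for both successors $x'$ of $x$.

By (\ref{eq:marked}), the ratio of the total masses of $m_k^*$ and $m_k$ is the $m_k$-average of $\log(1+h_1/h_2)$. This average is at least $(\log2)/2$ by symmetry, and at most $Cd^2$ by Lemma \ref{lem:vertex}. The product of the masses of the $m_{k_v}$ does not depend on the type. It follows that all the numbers $\nu(X_e)$ agree up to a factor $d^C$.

Fix an arrow $e\to e'$. At the marked vertex consider the event
\[
h_2\leq h_1,\qquad h_1/4\leq S\leq h_1/2.
\]
By (\ref{eq:marked}), it has $\pi_e$-measure at least $c/d^2$. On it the heights of the winner and of the loser agree up to a factor $3$. Now consider the vertex at the other end of the loser. If it is a leaf, the next opponent of the winner is the loser again, and $\kappa(x')\geq1/5$. Otherwise the next opponent is a rectangle adjacent to the loser at that vertex. By the reflection symmetry of $m_k$, with probability at least $1/2$ this rectangle is no taller than the loser was, independently of the marked vertex. In that case $\kappa(x')\geq1/4$.

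The arrow has probability $q_{\mathrm{loser}}/(q_a+q_b)\geq1/4$ on this event. Removing the exceptional set, we conclude that
\[
\Phi(e\to e')\geq c\,\eta\,d^{-2}\,\nu(X_e).
\]
Proposition \ref{prop:trees} now gives (\ref{eq:P2}) with $P_2=d^C$. By Theorem \ref{theo:criterion}, $\gap(\M)\geq d^{-C}$.

Finally, $\mathcal{H}^{\mathrm{hyp}}(2g-2)$ and $\mathcal{H}^{\mathrm{hyp}}(g-1,g-1)$ consist of the orientation covers of the surfaces in $\mathcal{Q}(2g-3,-1^{2g+1})$ and $\mathcal{Q}(2g-2,-1^{2g+2})$ \cite{KZ03}. Their $\mathrm{SO}(2)$-invariant functions pull back isometrically to these genus zero strata, and the pullback commutes with the Laplacian. So the same bound holds for them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:horo}]
Write $\gap(\M)=\delta(2-\delta)/4$ with $\delta\in(0,1]$. Then $\gamma\leq\gap(\M)<\delta$. We have $\|g_t\|=e^t$ and $\|u_t\|\geq t$ for $t>0$, so the decay of correlations follows from the result of \cite{Rat87} quoted in \S3. By the main theorem of \cite{AH21}, if horocycle correlations of smooth, compactly supported functions are $O(t^{-\gamma})$ with $\gamma\in(0,1)$, then proper orbit closures have Hausdorff codimension at least $\gamma/2$.
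\end{proof}

\end{document}
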